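\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{quest}{Question}
\newcommand{\g}{\mathfrak g}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\Sel}{\mathcal S}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\Sha}{{\rm III}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\epf}{\hfill$\square$\medskip}

\begin{document}

\title{Limits of rigid $p$-adic Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} We determine which $p$-adic representations of the Galois group of a number field, with values in a reductive group, are limits of geometric representations with open image and vanishing adjoint Selmer groups. The only conditions are local ones, at $p$ and at infinity. Nothing is assumed about $p$, the image, the residual image or the set of ramified primes.

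\section{Introduction}

Let $F$ be a number field with absolute Galois group $\Gamma$, and let $\Gamma_v\supset I_v$ be decomposition and inertia groups at a place $v$. Let $p$ be any prime and $E$ a finite extension of $\Q_p$ with ring of integers $\OO$. Let $G$ be a linear algebraic group over $E$ whose identity component $G^0$ is split reductive and not a torus. Write $G'$ for the derived group of $G^0$ and $\g$ for the Lie algebra of $G'$. A {\it representation} is a continuous homomorphism
$$\rho:\Gamma\to G(E).$$
It need not be semisimple, and it may ramify at infinitely many primes. Its {\it multiplier} is its composite with $G\to G/G'$; for $GL_n$ this is the determinant.

\begin{definition}
For an open subgroup $U$ of $G'(E)$, write $\rho'\equiv\rho \bmod U$ if $\rho'(\sigma)\rho(\sigma)^{-1}\in U$ for all $\sigma$. Representations $\rho_n$ with the same multiplier as $\rho$ converge to $\rho$ if, for every $U$, we have $\rho_n\equiv\rho\bmod U$ for large $n$. The same definitions apply to representations of $\Gamma_v$.
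\end{definition}

Khare [K] studied such limits for lifts of a fixed $\overline\rho:\Gal(\overline\Q/\Q)\to GL_2(k)$ with large image, for $p\ge7$. He considered the lifts constructed by Ramakrishna [R], whose deformation rings are equal to $W(k)$. By Theorem 1 of [K], a $W(k)$-valued lift is a limit of distinct Ramakrishna lifts exactly when it is minimal at $p$ and at the primes ramified in $\overline\rho$, and its other ramified primes are of the kind used in [R]. We work with the following characteristic zero form of Ramakrishna's condition, which makes sense for all $F$, $G$, $p$ and $E$.

\begin{definition}
A representation is rigid if it is finitely ramified and de Rham above $p$, its image contains an open subgroup of $G'(E)$, and the Bloch--Kato Selmer groups $H^1_f(F,\g)$ and $H^1_f(F,\g(1))$ for the adjoint action vanish.
\end{definition}

Call $\rho$ {\it odd} if $\dim\g^{\Gamma_v}$ is the number of positive roots of $\g$ for every $v\mid\infty$. This forces $F$ to be totally real, and it is the usual notion for $GL_2$. A de Rham representation is {\it regular} if its Hodge--Tate cocharacters are regular.

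\begin{theorem}\label{main}
A representation $\rho:\Gamma\to G(E)$ is a limit of pairwise non-conjugate rigid representations $\rho_n:\Gamma\to G(E)$ if and only if it is odd and, for each $v\mid p$, the restriction $\rho|_{\Gamma_v}$ is a limit of regular de Rham representations $\Gamma_v\to G(E)$.

In that case the $\rho_n$ can be chosen with two further properties. For each prime $v\nmid p$, the restriction $\rho_n|_{I_v}$ is conjugate to $\rho|_{I_v}$ for large $n$. At each $v\mid p$ where $\rho$ is regular de Rham, the $\rho_n$ have the Hodge type of $\rho$, and they are crystalline if $\rho$ is.
\end{theorem}

In particular every odd representation that is regular de Rham above $p$ is a limit of rigid ones with the same coefficient field. If we give up the de Rham condition, no hypothesis is left.

\begin{theorem}\label{all}
For every number field $F$ and every $\rho:\Gamma\to G(E)$ there is a finite extension $E'/E$ such that $\rho$ is a limit of finitely ramified representations $\Gamma\to G(E')$ whose images contain open subgroups of $G'(E')$.
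\end{theorem}

\noindent{\bf Remark:} Rigidity concerns the generic fibre of a deformation ring. We do not claim the integral statement of [K], that the ring equals $W(k)$, and it cannot hold in this generality. When $E/\Q_p$ is ramified, the reduction of $\rho$ modulo the square of the maximal ideal can be a non-trivial first order deformation of $\overline\rho$, and it is shared by all nearby representations (cf.\ [KR2]).

\medskip

The closest earlier results are lifting theorems for representations modulo $p^n$. For $GL_2$ these are due to Camporino--Pacetti [CP] and Khare--Ramakrishna [KR2]. For general $G$ they are due to Fakhruddin--Khare--Patrikis [FKP1], [FKP2] and Nikoloski--Patrikis [NP], and Nikoloski [N] forces ramification at the auxiliary primes of this method. All of these impose hypotheses on the residual representation; [FKP1] and [FKP2] also take $p$ large and allow $E$ to grow. Dotto and Thorne [DT] approximate irreducible, ordinary, finitely ramified two-dimensional representations with reducible reduction. Luo [Lu] lifts every mod $p$ representation into $GL_n$ to a finitely ramified one, after enlarging the coefficients and without a de Rham condition.

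Our proof uses several known ideas. From [FKP1] we take the integral tangent lattices, and the device of altering the last few digits of an approximate solution. The counting argument in Proposition \ref{exact} is of the kind used in [Lu]. Lemma \ref{kummer} is a form of Neukirch's two-prime argument [NSW, \S9.5] and plays the role of the doubling method of [KLR]. Section 4 adapts Shafarevich's shrinking process [NSW, \S9.6] so that inertia stays unipotent; a related use of many auxiliary variables occurs in [Lu]. Forcing ramification at auxiliary primes goes back to [KR1].

The paper is arranged as follows. Section 2 deduces both theorems from one approximation result, Proposition \ref{approx}, which is proved in Sections 3--6. Section 3 introduces the auxiliary primes. In Section 4 we perturb $\rho$, to high finite precision, so that its image becomes open. From then on all error terms are bounded, and Section 5 turns this approximate solution into an exact, finitely ramified one. Section 6 makes it rigid. Section 7 records two questions.

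\section{Converging sequences of rigid representations}

Fix $\rho$. All representations below, global or local, have the multiplier of $\rho$. Write $\g=\bigoplus\g_i$, where the $\g_i$ are the minimal $\rho(\Gamma)$-stable ideals.

\begin{definition}
A smooth condition at $v$ is a set $\X$ of representations of $\Gamma_v$ with the following properties. Evaluation at some $k$ topological generators of $\Gamma_v$ identifies $\X$ with an $E$-analytic submanifold of $G(E)^k$. Each tangent space, viewed by right translation as a subspace of $Z^1(\Gamma_v,\g)$, contains the coboundaries and is a direct sum of subspaces of the $Z^1(\Gamma_v,\g_i)$, of constant dimensions $d_i(\X)$.
\end{definition}

For $v\mid\infty$ a $G'(E)$-conjugacy class is a smooth condition, with $d_i=\dim\g_i-\dim\g_i^{\Gamma_v}$.

\begin{prop}\label{approx}
For every open subgroup $U$ of $G'(E)$ there is an open subgroup $U'$ with the following property. Let $S$ be a finite set of places containing those above $p$ and $\infty$. For $v\in S$ let $\X_v$ be a smooth condition containing a representation congruent to $\rho|_{\Gamma_v}$ mod $U'$. Assume that
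$$\delta_i:=\sum_{v\in S}\bigl(d_i(\X_v)-\dim\g_i\bigr)\ge0\qquad\hbox{for all }i.$$
Then there is a finitely ramified $\rho'\equiv\rho\bmod U$ such that $\rho'|_{\Gamma_v}$ lies in a $U$-conjugate of $\X_v$ for $v\in S$, the image of $\rho'$ contains an open subgroup of $G'(E)$, and $\rho'$ ramifies at some prime outside $S$.

If all $\delta_i$ are zero, we can also arrange that no non-zero class in $H^1(\Gamma,\g)$, for the action through $\rho'$, is tangent to these conditions at $S$ and lies in $H^1_f$ outside $S$.
\end{prop}

To apply this we need smooth conditions through arbitrary points, including singular points of the local deformation spaces. We obtain them by fixing the monodromy operator. Let $Z^1_f$ denote the space of cocycles whose class lies in $H^1_f$.

\begin{lemma}\label{local}
Let $v$ be finite and let $x$ be a representation of $\Gamma_v$, de Rham if $v\mid p$. There is a smooth condition $\X\ni x$ whose tangent space at every point is $Z^1_f(\Gamma_v,\g)$. If $v\nmid p$, its points are conjugate to $x$ on $I_v$, and $d_i(\X)=\dim\g_i$. If $v\mid p$, its points are de Rham with the Hodge type of $x$, they are crystalline if $x$ is, and $d_i(\X)=\dim\g_i+\dim_E D_{\rm dR}(\g_i)/{\rm Fil}^0$.
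\end{lemma}

\pf The dimensions follow from the description of the tangent spaces and [BK, \S3]. Let $v\nmid p$, let $\phi$ be a Frobenius element, and let $Z\subset G'$ be the centraliser of $x(I_v)$. The $G'$-conjugates of the pairs $(x|_{I_v},z\,x(\phi))$ with $z\in Z$ form the smooth variety $G'\times^Z Zx(\phi)$. Its $E$-points near $x$ are representations of $\Gamma_v$. Its tangent vectors are the cocycles that are coboundaries on $I_v$, as required.

Let $v\mid p$, and let $x$ become semistable over a Galois extension $F'/F_v$ with finite group $J$. The representations near $x$ are the $E$-points of an affinoid carrying a universal family. By [Ki, \S2.5] and [Be, \S5], there is a closed subspace ${\rm Sp}\,A$ whose points in finite $E$-algebras are those that are semistable over $F'$ with weights in a given large interval. Moreover $D_A=D_{{\rm st},F'}(\g)$ is locally free over $A$ and commutes with base change. It is a semisimple Lie algebra with an action of $J$, and its monodromy operator is given by an element $\mathsf N_A\in D_A^J$. Semisimple Lie algebras with a finite group action have no non-trivial deformations. So near $x$ we may identify $D_A$ with $D\otimes A$, where $D$ is the fibre at $x$. Put $\mathfrak d=D^J$. Let $Y$ be the locally closed subspace on which $\mathsf N_A$ lies in the orbit of $\mathsf N_x$ under the connected group of automorphisms of $D$ with Lie algebra $\mathfrak d$.

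Let $y\in Y(E)$, and let $B$ be an Artinian local $E$-algebra with maximal ideal $\mathfrak m$ and residue field $E$. A lift of $y$ to a $B$-point of ${\rm Sp}\,A$ gives a tensor functor from representations of $G$ to filtered $(\varphi,\mathsf N,J)$-modules over $B$. As $G'$ is smooth and $J$ is finite, we may take the underlying modules and the action of $J$ to be constant. The remaining data are then
$$\exp(a)\varphi_y,\qquad \mathsf N_y+n,\qquad \exp(b){\rm Fil}_y,$$
with $a,n\in\mathfrak d\otimes\mathfrak m$ and $b\in D_{\rm dR}(\g)\otimes\mathfrak m$. The lift lies in $Y$ exactly when we can take $n=0$, and then the relation $\mathsf N\varphi=p\varphi\mathsf N$ reads $[\mathsf N_y,a]=0$. Conversely, a pair $(a,b)$ with $[\mathsf N_y,a]=0$ defines successive extensions of admissible modules. By [CF] it comes from a lift of $y$, unique up to conjugation by $\exp(\g\otimes\mathfrak m)$. The condition on $(a,b)$ is linear, so $Y$ is smooth at $y$.

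A tangent vector to ${\rm Sp}\,A$ at $y$ gives an extension $W$ of $E$ by $\g$. It is tangent to $Y$ exactly when $1\in E$ lifts to an element of $D_{\rm st}(W)$ killed by $\mathsf N$, that is, to an element of $D_{\rm cris}(W)$. This is the definition of $H^1_f$. Hodge types are locally constant, so a neighbourhood of $x$ in $Y(E)$ is the required $\X$. If $x$ is crystalline we take $F'=F_v$, and the orbit is $\{0\}$. \epf

\noindent{\bf Proof of Theorem \ref{main}:} Given local representations above $\infty$ and de Rham ones above $p$, put
$$\delta_i=\sum_{v\mid p}\dim_E D_{\rm dR}(\g_i)/{\rm Fil}^0-\sum_{v\mid\infty}\dim\g_i^{\Gamma_v}.$$
Let $\g_i$ have $n_i$ positive roots. The first sum is at most $[F:\Q]n_i$. The second is at least $[F:\Q]n_i$, because an involution fixes a space of dimension at least $n_i$, and $\dim\g_i>2n_i$. Thus $\delta_i\le0$, with equality for all $i$ exactly in the odd regular case. For a geometric representation whose image contains an open subgroup of $G'(E)$, the Greenberg--Wiles formula gives
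\begin{equation}\label{gw}
\dim H^1_f(F,\g)-\dim H^1_f(F,\g(1))=\sum_i\delta_i.
\end{equation}
So rigid representations are odd and regular. Oddness passes to limits, and the conditions of the theorem are necessary.

Assume that they hold. Take a decreasing basis of open subgroups of $G'(E)$, and suppose that $\rho_1,\dots,\rho_{n-1}$ have been found. Let $U$ be the $n$-th subgroup. Let $S$ consist of the places above $p\infty$, the primes of norm at most $n$, and the primes ramified in $\rho_1,\dots,\rho_{n-1}$. For $v\mid p$ choose a regular de Rham $x_v\equiv\rho|_{\Gamma_v}\bmod U'$, equal to $\rho|_{\Gamma_v}$ if possible. For the other $v\in S$ put $x_v=\rho|_{\Gamma_v}$. Let $\X_v$ be the conjugacy class of $x_v$ if $v\mid\infty$, and the condition of Lemma \ref{local} otherwise. All $\delta_i$ vanish, so Proposition \ref{approx} gives $\rho_n$ with $H^1_f(F,\g)=0$. It is rigid by (\ref{gw}). It ramifies outside $S$, so it is not conjugate to any of its predecessors. \epf

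\noindent{\bf Proof of Theorem \ref{all}:} Let $v\mid p$. The representations $\kappa\cdot\rho|_{\Gamma_v}$, where $\kappa$ takes values near $1$ in the normal subgroup with Lie algebra $\g_i$, are the points of an affinoid $Y_i$. Its completed local ring at $\rho|_{\Gamma_v}$ has a presentation with $\dim Z^1(\Gamma_v,\g_i)$ variables and $\dim H^2(\Gamma_v,\g_i)$ relations. By the local Euler characteristic formula, a component through this point has dimension at least $(1+[F_v:\Q_p])\dim\g_i$.

Let $Y_i^\circ$ be the dense open part of such a component on which $Y_{i,\rm red}$ is smooth. Its tangent spaces contain the coboundaries. Normalising a curve through $\rho|_{\Gamma_v}$ that meets $Y_i^\circ$ shows that this point lies in the closure of $Y_i^\circ(E')$ for some finite $E'/E$. Choose one $E'$ for all $v$ and $i$. Put $\X_v=\prod_iY_i^\circ(E')$, and use conjugacy classes at infinity. There are at most $[F:\Q]$ infinite places, so $\delta_i\ge0$. Now apply Proposition \ref{approx} over $E'$. \epf

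\section{Auxiliary primes}

We begin the proof of Proposition \ref{approx}. A {\it root vector} is a non-zero element of a root space of some split Cartan subalgebra of $\g$. Root vectors span $\g$, and they are permuted by ${\rm Aut}(\g)$ and by $E^\times$. Hence there is a $\rho(\Gamma)$-stable $\OO$-lattice $L=\bigoplus L_i$ in $\g$ with a $\Z_p$-basis $\{X_l\}$ of root vectors. After scaling we may assume that $[L,L]\subset p^3L$ and that $\exp$ maps $L$ onto an open subgroup of $U$. Put
$$U_j=\exp(p^jL),\qquad H=U_0\,\rho(\Gamma),\qquad M_m=L/p^mL.$$
The $U_j$ are normal in $H$, and $U_1$ is the Frattini subgroup of $U_0$. For $j\ge m$ the group $U_j$ acts trivially on $M_m$, and $Y\mapsto\exp(p^jY)$ identifies $M_m$ with $U_j/U_{j+m}$.

Representations congruent to $\rho$ mod $U_0$ correspond to $U_0$-valued cocycles, so they correspond bijectively to those congruent to ${\rm Ad}\,\rho$. This bijection preserves finite ramification. Indeed $H$ embeds in ${\rm Aut}(\g)\times H/U_0$, and $\Gamma\to H/U_0$ is finitely ramified because $H/U_0$ has an open subgroup of the form $\Z_p^n$. {\it We therefore assume from now on that $G={\rm Aut}(\g)$.} Then each $H/U_j$ is finite. We shrink all local conditions so that their points are congruent to $\rho$ mod $U_0$.

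Let $\varepsilon$ be the $p$-adic cyclotomic character and put
$$\HH=(U_0\times1)\cdot(\rho,\varepsilon)(\Gamma)\subset G(E)\times\Z_p^\times.$$
This group is compact and open, since it contains $U_0\times\varepsilon(\rho^{-1}(U_0))$. A lift $r:\Gamma\to H/U_N$ of $\rho\bmod U_0$ is {\it full} if $r(\ker\varepsilon)\supset U_0/U_N$. We allow $N=\infty$, with $U_\infty=1$. Fullness depends only on $r\bmod U_1$, and it implies that $(r,\varepsilon)$ maps $\Gamma$ onto $\HH/U_N$. We write $M^*$ for the Cartier dual of a finite module $M$.

\begin{lemma}\label{bound}
There is an integer $c\ge1$ with the following properties.
\begin{itemize}
\item For all $m$, and for $M=M_m$ or $M_m^*$, the groups $H^0(\HH,M)$ and $H^1(\HH,M)$ have order at most $p^c$.
\item If $\Lambda$ is $L_i$ or ${\rm Hom}(L_i,\Z_p(1))$ and $y\in\Lambda\setminus p\Lambda$, then the $\Z_p$-span of $\HH y$ contains $p^c\Lambda$.
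\end{itemize}
\end{lemma}

\pf Put $V=\Lambda[1/p]$. The Lie algebra of $U_0$ is semisimple and $V^{U_0}=0$. Lazard's comparison with Lie algebra cohomology [La, V.2.4] gives $H^1(U_0,V)=0$, so $H^0(\HH,V)=H^1(\HH,V)=0$. The groups $H^j(\HH,\Lambda)$ are finitely generated over $\Z_p$, and the first claim follows from the long exact sequence for multiplication by $p^m$.

A $U_0$-stable $\Q_p$-subspace of $\g$ is a sum of simple ideals, so $V$ is irreducible over $\Q_p[\HH]$. Thus the span of $\HH y$ is open. It is locally constant in $y$ by Nakayama's lemma, and compactness gives the second claim. \epf

We shall prove Proposition \ref{approx} with $U'=U_{N_0}$, where $N_0=8c+8$.

\medskip
\noindent{\bf Duality.} Let $\Sigma$ be a finite set of places containing those above $p\infty$, and let $\Gamma_\Sigma$ be the largest quotient of $\Gamma$ unramified outside $\Sigma$. Let $M$ be a finite $p$-primary $\Gamma_\Sigma$-module. Subgroups $\LL_v\subset H^1(\Gamma_v,M)$ for $v\in\Sigma$ define a Selmer group $\Sel\subset H^1(\Gamma_\Sigma,M)$, and their annihilators define $\Sel^*\subset H^1(\Gamma_\Sigma,M^*)$. We use the following facts. The first three are in [NSW, \S\S8.6--8.7], and the last follows from Chebotarev's theorem.
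\begin{itemize}
\item[(D1)] $\Sha^2(M)$ is dual to $\Sha^1(M^*)\subset\Sel^*$. The analogous groups for $\Gamma$ and all places are finite.
\item[(D2)] A family of local classes orthogonal to $\Sel^*$ agrees with a global class modulo the $\LL_v$. A character of $\bigoplus\LL_v$ that kills $\Sel$ is given by pairing with a class in $H^1(\Gamma_\Sigma,M^*)$.
\item[(D3)] $\displaystyle\frac{|\Sel|}{|\Sel^*|}=\frac{|H^0(\Gamma,M)|}{|H^0(\Gamma,M^*)|}\prod_{v\in\Sigma}\frac{|\LL_v|}{|H^0(\Gamma_v,M)|}$.
\item[(D4)] Let $\Omega/F$ be a finite Galois extension splitting $M^*$. There is a finite set $T'$ of primes outside $\Sigma$, split in $\Omega$, such that every class in $H^1(\Gamma_{\Sigma\cup T'},M^*)$ vanishing at $T'$ is inflated from $\Gal(\Omega/F)$.
\end{itemize}

\noindent{\bf Special primes.} For a prime $w\nmid p$ of norm $q_w$, let $\phi_w$ be an arithmetic Frobenius and $\tau_w$ a generator of the pro-$p$ quotient of $I_w$. We choose $\Gamma_w$, $\phi_w$ and $\tau_w$ when $w$ is introduced.

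Let $\NN$ be the set of triples $(g,Y,q)\in U_0\times L\times E^\times$ such that $g$ is regular semisimple, $q\ne1$ is a simple eigenvalue of $g$ on $\g$, and $gY=qY$. The $q$-eigenspace is a root space $\g_\alpha$ for the Cartan subalgebra $\mathfrak t$ fixed by $g$. Simple eigenvalues and their eigenlines vary analytically, so $\NN$ is a manifold of dimension $\dim\g+1$. The differential of $q$ is a non-zero multiple of $\alpha$ composed with the projection $\g\to\mathfrak t$. We write $\lambda$ for a multiple of this form with $\lambda(L)=\OO$. In particular $q$ is a submersion.

The assignment $\phi_w\mapsto g$, $\tau_w\mapsto\exp Y$ makes the fibre $q=q_w$ a smooth condition at $w$, with $d_i=\dim\g_i$. We call it the {\it special} condition. Where $Y=0$, its tangent space is
\begin{equation}\label{tangent}
\{z:\ \lambda(z(\phi_w))=0,\ z(\tau_w)\in\g_\alpha\}.
\end{equation}
Where $Y\neq0$, its tangent space is $Z^1_f$, because near such a point it contains the condition of Lemma \ref{local} and has the same dimension.

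For a root vector $X\in L$ belonging to $(\mathfrak t,\alpha)$, choose $h\in\mathfrak t\cap L$ on which the roots take distinct non-zero values in $p^2\Z_p$. We take $h$ so small that $\theta_X=(\exp h,\exp\alpha(h))$ lies in $\HH$. For $a\ge0$ the set
$$C(X,a)=\{(\exp(uh),\,sX,\,\exp(u\alpha(h))):\ u\in p^a\Z_p^\times,\ s\in\OO\}$$
is a compact subset of $\NN$. When $q_w\in1+\alpha(h)\Z_p$, put $g_w=\exp(h\log q_w/\alpha(h))$, so that $g_wX=q_wX$.

Given $N$, we write $N'>N$ for an integer so large that the following holds for the finitely many $X$ and $a$ in use. If $q_w\equiv1\bmod p^{N'}$, then $g_w\in U_N$. If $q_w\equiv\exp(p^a\alpha(h))\bmod p^{N'}$, then
\begin{equation}\label{gwlift}
g_w\equiv\exp(p^ah)\bmod U_{N+1},\qquad(g_w,sX,q_w)\in C(X,a)\quad(s\in\OO).
\end{equation}

\noindent{\bf Kummer classes.} Let $e$ be a power of $p$. Let $K/F$ be a finite Galois extension with group $\Delta$ and $\mu_e\subset K$, and identify $\mu_e$ with $\Z/e$. For a finite set $T$ of places of $F$ put $K_T=\prod_{w\mid T}K_w^\times/K_w^{\times e}$. Let $(\ ,\ )_T$ be the product of the Hilbert symbols on $K_T$.

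Let $M$ be a finite $(\Z/e)[\Delta]$-module. For $b\in K^\times$ with Kummer character $\chi_b$, and for $Y\in M$, put $[b,Y]={\rm cor}_{K/F}(\chi_bY)\in H^1(\Gamma,M)$. Local corestrictions define $[x,Y]\in\bigoplus_{v\in T}H^1(\Gamma_v,M)$ for $x\in K_T$, compatibly with localisation. If $v\nmid p$ splits in $K$ and the $Y_l$ generate $M$, every class at $v$ has the form $\sum[x_l,Y_l]$ with the $x_l$ supported above $v$.

\begin{lemma}\label{kummer}
Let $T$ contain the places above $p\infty$. Let $\Omega\supset K$ be finite Galois over $F$ and unramified outside $T$. Let $x_1,\dots,x_n\in K_T$ have trivial Artin symbols in $\Gal(\Omega/K)^{\rm ab}\otimes\Z/e$, and suppose that $(x_k,\sigma x_l)_T=1$ for all $k,l$ and all $\sigma\in\Delta$. Let $Y_l\in M$ and $\gamma_l\in\Gal(\Omega/K)$.

Then there is a class $f\in H^1(\Gamma,M)$ that restricts to $2\sum[x_l,Y_l]$ on $T$, and is unramified outside $T$ except at two new primes for each $l$. At these two primes $w$,
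$$\phi_w|_\Omega=\gamma_l^e,\qquad f(\phi_w)=0,\qquad f(\tau_w)=Y_l.$$
\end{lemma}

\pf First let $n=1$ and drop the index. Let $A$ be the maximal abelian extension of $K$ of exponent $e$ unramified outside $T$. Both $\gamma^e$ and the Artin symbol of $x$ are trivial on $A\cap\Omega$. So there are primes $\mathfrak p$ of $K$, split over $F$, with Frobenius $\gamma^e$ in $\Omega$ and ${\rm Art}(x)^{-1}$ in $A$. For such a prime, class field theory gives $a\in K^\times$ with image $x$ in $K_T$ and with divisor congruent to $\mathfrak p$ modulo $e$ outside $T$.

We choose such pairs $(\mathfrak p_1,a_1),(\mathfrak p_2,a_2),\dots$ successively, above distinct primes of $F$, so that the $e$-th power residue symbols satisfy
\begin{equation}\label{symbols}
\Bigl(\frac{\sigma a_i}{\mathfrak p_j}\Bigr)=\Bigl(\frac{\sigma a_i}{\mathfrak p_i}\Bigr)^{-1}\qquad(i<j,\ \sigma\ne1).
\end{equation}
Chebotarev's theorem allows this. Indeed $K(\sqrt[e]{\sigma a_i})$ has degree $e$, is totally ramified at $\sigma\mathfrak p_i$, and is otherwise unramified outside $T$. Hence these fields and $A\Omega$ are linearly disjoint over $K$.

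By the pigeonhole principle there are $i<j$ such that $(\frac{\sigma a_i}{\mathfrak p_i})=(\frac{\sigma a_j}{\mathfrak p_j})=:s_\sigma$ for all $\sigma\ne1$. Since $(\sigma x,x)_T=1$, Hilbert reciprocity for $\sigma a_k$ and $a_l$ gives
$$\Bigl(\frac{\sigma a_k}{\mathfrak p_l}\Bigr)=\Bigl(\frac{a_l}{\sigma\mathfrak p_k}\Bigr)=\sigma\Bigl(\frac{\sigma^{-1}a_l}{\mathfrak p_k}\Bigr)\qquad(\sigma\ne1).$$
Taking $k=l=i$ shows that $s_\sigma=\sigma(s_{\sigma^{-1}})$. Taking $(k,l)=(j,i)$ and using (\ref{symbols}) then shows that $(\frac{\sigma a_j}{\mathfrak p_i})=s_\sigma^{-1}$. Put $b=a_ia_j$. For $\sigma\ne1$ the element $\sigma b$ is an $e$-th power at both $\mathfrak p_i$ and $\mathfrak p_j$. So at the two primes of $F$ below them, $f=[b,Y]$ restricts to $\chi_bY$. Here $\chi_b$ is surjective on inertia, so we may choose $\phi_w$ and $\tau_w$ with $\chi_b(\phi_w)=0$ and $\chi_b(\tau_w)=1$.

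For general $n$, first construct $b_1$ in this way. Add its two primes to $T$, extend the other $x_l$ by $1$ there, and adjoin all $\sqrt[e]{\sigma b_1}$ to $\Omega$. This replaces $\Gal(\Omega/K)$ by $\Gal(\Omega/K)\times\mu_e^\Delta$. The hypotheses persist, because $(x_l,\sigma b_1)_T=(x_l,\sigma x_1)_T^2=1$. Continue with $b_2$ and any lift of $\gamma_2$, and so on. If $k\neq l$, then $b_k$ is an $e$-th power at every place above the primes attached to $l$. For $k>l$ this is built into $x_k$, and for $k<l$ it holds because the Frobenius is an $e$-th power. Hence $f=\sum[b_l,Y_l]$ has the stated properties. \epf

\section{Enlarging the image}

The bounds of Lemma \ref{bound} are useful only for a full representation known to a precision much larger than $c$. We construct one by introducing many variables, and then substituting among them to remove the obstructions.

A {\it substitution} $n\to s$ sends each of the variables $t_1,\dots,t_n$ to $0$ or to one of $t_1,\dots,t_s$, in such a way that all of $t_1,\dots,t_s$ occur. Call a functor $\Phi$ from substitutions to abelian groups {\it shrinkable} if for every $s$ there is an $n$ such that each element of $\Phi(n)$ is killed by some substitution $n\to s$. Quotients of shrinkable functors are shrinkable. So are extensions, as one sees by substituting twice. Let $\Sym^j(n)$ be the group of integral forms of degree $j$ in $t_1,\dots,t_n$.

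\begin{lemma}\label{ramsey}
For a finite abelian group $A$ and $d\ge1$, the functor $A\otimes(\Z^n)^{\otimes d}$ is shrinkable. Hence so is $A\otimes\Sym^i\otimes\Sym^j$ when $i+j\ge1$.
\end{lemma}

\pf Put $b=d!\,|A|$ and consider a tensor $(\xi_{i_1\dots i_d})$. If $n$ is large in terms of $s$, $d$ and $|A|$, Ramsey's theorem gives $sb$ indices on which $\xi_{i_1\dots i_d}$ depends only on the order relations among $i_1,\dots,i_d$. Divide them into $s$ consecutive blocks of size $b$. Send the variables of the $k$-th block to $t_k$, and all other variables to $0$. In any coefficient of the new tensor, the number of tuples with given order relations is $0$ or $\prod_k\binom b{d_k}$, where $0\le d_k\le d$ and some $d_k$ is positive. This number is divisible by $|A|$. \epf

\begin{prop}\label{image}
For every $N\ge1$ there are a finite set $T\supset S$ and a full $r:\Gamma\to H/U_N$ with the following properties. For $v\in T$, the restriction $r|_{\Gamma_v}$ is $U_0$-conjugate to $\rho|_{\Gamma_v}\bmod U_N$. At each prime $w\notin T$ where $r$ ramifies, $r|_{\Gamma_w}$ lifts to $H$. Finally, $r\bmod U_1$ ramifies at some prime outside $T$.
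\end{prop}

\pf Let $K$ be the field cut out by $\rho\bmod U_N$ and $\mu_{p^{N'}}$. Put $\Delta=\Gal(K/F)$ and $e=p^N$. Let $T$ consist of $S$ and the primes ramified in $K$. For $0\le j\le N$ put
$$P_j(n)=\bigoplus_{i=1}^j(p^{i-1}L/p^NL)\otimes\Sym^i(n).$$
We give this set the Campbell--Hausdorff group law, discarding terms of degree greater than $j$ in the variables. The Campbell--Hausdorff term of length $k$ has denominators of valuation at most $k-1$, and $[L,L]\subset p^3L$. So the non-linear terms of degree $i$ have coefficients in $p^iL$. Thus $P_j(n)$ is a finite group, on which $\Delta$ acts through $\rho$. For the same reason, the elements whose degree $j$ coefficients lie in $B=p^jL/p^NL$ form a subgroup $P_j'(n)$. There is a central extension
$$0\to B\otimes\Sym^j(n)\to P_j'(n)\to P_{j-1}(n)\to1.$$
Substitutions induce $\Delta$-equivariant surjections on all these groups.

The elements $p^{i-1}X_l\otimes\mathbf t$, with $\mathbf t$ a monomial of degree $i$ and $1\le i\le j$, generate $P_j(n)$. We call them {\it standard}. A continuous cocycle $\kappa:\Gamma\to P_j(n)$ is {\it good} if:
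\begin{itemize}
\item it is a coboundary on $\Gamma_v$ for each $v\in T$;
\item each prime $w\notin T$ at which it ramifies splits in $K$, has $\kappa(\phi_w)=1$, and has $\kappa(\tau_w)$ standard;
\item every standard element occurs as some $\kappa(\tau_w)$.
\end{itemize}
Substitutions preserve goodness. We show by induction on $j$ that good cocycles exist for every number $s$ of variables. The case $j=0$ is trivial. For the inductive step, start with a good cocycle $\kappa$ in $P_{j-1}(n)$. We shall make three substitutions. Each kills an element of a shrinkable functor that depends only on $K$, $L$, $N$ and $j$, so for large $n$ we can end with $s$ variables. We keep the same notation after each substitution.

{\it Lifting.} The cocycle $\kappa$ has local lifts $\kappa_v$ to $P'_j$ at every place. At $T$ take a coboundary. At the other ramified primes use the same formulas for $\phi_w$ and $\tau_w$, which is possible because $q_w\equiv1\bmod e$. Elsewhere take unramified lifts. So the global obstruction lies in $\Sha^2(\Gamma,B)\otimes\Sym^j$. After a substitution it vanishes, and there is a lift $\tilde\kappa:\Gamma\to P'_j$.

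{\it Matching the local lifts.} Let $\Sigma\supset T$ be a finite set containing the primes ramified in $\tilde\kappa$. Include in $\Sigma$ some further primes that split in $K$ and at which $\kappa$ is trivial. Choose the unramified lifts $\kappa_v$ at these primes so that their Frobenius values generate $B\otimes\Sym^j$.

The differences between $\tilde\kappa$ and $\kappa_v$, for $v\in\Sigma$, are classes in $H^1(\Gamma_v,B)\otimes\Sym^j$. By local duality they define an element of $H^1(\Delta,B^*)^\vee\otimes\Sym^j$, which we kill by a second substitution. Choose $T'$ by (D4), applied to $B$ and $K$. By (D2), with no condition at $T'$, we can change $\tilde\kappa$ by a central cocycle so that it is cohomologous to $\kappa_v$ for $v\in\Sigma$ and unramified outside $\Sigma\cup T'$. Let $\Omega/K$ be the extension cut out by $\tilde\kappa$. Our choice of Frobenius values gives $\Gal(\Omega/K)=P_j'$.

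{\it Removing the ramification at $T'$.} For $w\in T'$ the element $\tilde\kappa(\tau_w)$ lies in $B\otimes\Sym^j$. This group is contained in $2M$, where $M=(p^{j-1}L/p^NL)\otimes\Sym^j$ is central in $P_j$. So there are elements
$$x_l=\sum_{\mathbf t}x_{l,\mathbf t}\otimes\mathbf t\in K_{\Sigma\cup T'}\otimes\Sym^j,$$
supported above $T'$, such that $2\sum_{l,\mathbf t}[x_{l,\mathbf t},p^{j-1}X_l\otimes\mathbf t]$ takes the value $-\tilde\kappa(\tau_w)$ on $\tau_w$ for each $w\in T'$.

The Artin symbol of $x_l$ lies in $(P_j')^{\rm ab}\otimes\Z/e\otimes\Sym^j$. Filtering $P'_j$ by degree and using Lemma \ref{ramsey} shows that this functor is shrinkable. The Hilbert symbol of $x_k$ and $\sigma x_l$ lies in $\mu_e\otimes\Sym^j\otimes\Sym^j$. The number of indices $k,l,\sigma$ does not depend on the number of variables. So a third substitution, applied to both $\tilde\kappa$ and the $x_l$, kills all these symbols.

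Lemma \ref{kummer} now applies to the $x_{l,\mathbf t}$, with every $\gamma$ equal to $1$, and gives an $M$-valued cocycle $f$. The cocycle $f\tilde\kappa:\Gamma\to P_j$ is unramified at $T'$ and cohomologous to $\kappa_v$ at $v\in\Sigma$. At the new primes it kills Frobenius, and its values on inertia generators are the standard elements of degree $j$. So it is good, and the induction is complete.

Setting $t_1=1$ gives an equivariant homomorphism $P_N(1)\to U_0/U_N$. Let $\kappa$ be the image of a good cocycle and put $r=\kappa\rho\bmod U_N$. At a ramified prime $w\notin T$ we have $r(\phi_w)=1$ and $r(\tau_w)=\exp(p^{i-1}X_l)$ for some $i$ and $l$. This lifts to $H$ by $\phi_w\mapsto g_w$, $\tau_w\mapsto\exp(p^{i-1}X_l)$. Every $\exp X_l$ occurs as some $r(\tau_w)$. These elements generate $U_0$, and $\varepsilon(\tau_w)=1$. So $r$ is full, and $r\bmod U_1$ ramifies outside $T$. \epf

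\section{From infinite to finite ramification}

Apply Proposition \ref{image} with $N=N_0$, and let $\Sigma_0$ consist of $T$ and the primes ramified in $r$. For $v\in S$, the restriction $r|_{\Gamma_v}$ lifts to a point of a $U_0$-conjugate of $\X_v$. For $v\in\Sigma_0\setminus S$ choose a lift to $H$, and let $\X_v$ be the condition through it given by Lemma \ref{local}.

\begin{definition}
A system of level $N\le\infty$ consists of a finite set $\Sigma\supset\Sigma_0$, a full $r:\Gamma_\Sigma\to H/U_N$, and for each $v\in\Sigma$ a smooth condition together with a point $\rho_v$ of it that lifts $r|_{\Gamma_v}$. The condition is a $U_0$-conjugate of $\X_v$ for $v\in\Sigma_0$, and it is the special condition for $v\notin\Sigma_0$.
\end{definition}

We have just built a system of level $N_0$. All later systems will have the same $r\bmod U_1$. Write $K_m$ for the field cut out by $r\bmod U_m$ and $\mu_{p^m}$, and put $\Omega_N=K_N(\mu_{p^{N'}})$. By fullness, $\Gal(\Omega_N/F)$ is a quotient of $\HH$.

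\begin{lemma}\label{linear}
Let $m>2k$ and $N\ge2m$. Let $r:\Gamma_\Sigma\to H/U_N$ have local lifts $\rho_v$ to $H$ for $v\in\Sigma$. Let $\LL_v\subset H^1(\Gamma_v,M_m)$ be subgroups with $p^k\Sel^*=0$. Then there is a homomorphism $r':\Gamma_\Sigma\to H/U_{N+m-2k}$, congruent to $r$ mod $U_{N-2k}$, such that $r'|_{\Gamma_v}=\exp(p^{N-2k}z_v)\rho_v$ for cocycles $z_v$ with classes in $\LL_v$.
\end{lemma}

\pf The obstruction $o$ to lifting $r$ to $H/U_{N+m}$ lies in $\Sha^2(M_m)$, so $p^ko=0$ by (D1). But $p^ko$ is the obstruction to lifting $r\bmod U_{N-k}$ to $H/U_{N+m-k}$. Let $\tilde r$ be such a lift, and write $\tilde r|_{\Gamma_v}=\exp(p^{N-k}y_v)\rho_v$. The family $(p^ky_v)$ is orthogonal to $\Sel^*$. By (D2) there is a global cocycle $f$ such that each $z_v=p^ky_v-f|_{\Gamma_v}$ has its class in $\LL_v$. Take $r'=\exp(-p^{N-2k}f)\,\tilde r\bmod U_{N+m-2k}$. \epf

\begin{prop}\label{deep}
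There are systems of every finite level $N\ge N_0$ with the following properties. The lifts at $\Sigma_0$ are $U_0$-conjugate to the original ones. The lifts at the other primes are $U_0$-conjugate to points of the fixed compact set $\bigcup_lC(X_l,8c+8)$.
\end{prop}

\pf We pass from level $N$ to level $N+1$. Choose $T'$ by (D4), applied to $M_{2c+1}$ and $\Omega_N$. Put $\LL_v=0$ on $\Sigma$. On $T'$ take the trivial lift and let $\LL_v$ be the whole group. By Lemma \ref{bound}, $p^c$ kills the dual Selmer group. Lemma \ref{linear} then gives $\tilde r:\Gamma_{\Sigma\cup T'}\to H/U_{N+1}$ that is congruent to $r$ mod $U_{N-2c}$, and is $U_0$-conjugate to $\rho_v\bmod U_{N+1}$ at each $v\in\Sigma$.

Put $m=4c+4$, $e=p^m$ and $K=K_m$. Identify $M_m$ with $U_{N+1-m}/U_{N+1}$, and let $\Omega$ be cut out by $\tilde r$ and $\mu_{p^{N'}}$. For $w\in T'$ we have
$$\tilde r(\Gamma_w)\subset p^{2c+3}M_m\subset2p^{2c+2}M_m.$$
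So there are $p^{2c+2}$-th powers $x_l\in K_{\Sigma\cup T'}$, supported above $T'$, such that $2\sum[x_l,X_l]$ cancels the ramification of $\tilde r$ at $T'$. Their Hilbert symbols are $e$-th powers, hence trivial. Their Artin symbols in $\Omega$ are trivial, because the decomposition groups at $T'$ are killed by $p^{2c+1}$.

Apply Lemma \ref{kummer} with $\gamma_l=\theta_{X_l}^{\,e}$, which fixes $K$, and put $r'=\exp(p^{N+1-m}f)\tilde r$. This is unramified at $T'$, and at $\Sigma$ it has changed only by conjugation. At a new prime $w$ we have $r'(\phi_w)=\exp(p^{2m}h)$ and $r'(\tau_w)=\exp(p^{N+1-m}X_l)$, where $h$ is attached to $X_l$. By (\ref{gwlift}) this lifts to a point of $C(X_l,2m)$. \epf

The set $\Sigma$ grows with $N$. To stop its growth we let the local lifts move. For a point $x$ of a smooth condition, let $Z_x$ be the lattice of $L$-valued cocycles in the tangent space. For a system of level $N\ge m$, let $\LL_{v,m}$ be the image of $Z_{\rho_v}$ in $H^1(\Gamma_v,M_m)$. These subgroups define Selmer groups $\Sel_m$ and $\Sel_m^*$. They are $\OO$-modules, and they split into summands indexed by the ideals $\g_i$.

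\begin{lemma}\label{compare}
Let $j\le m\le N$. The following hold in each summand.
\begin{itemize}
\item[(a)] $|p^j\Sel_m^*|\le p^{3c}|p^j\Sel_m|$. If $\delta_i=0$, the same holds with $\Sel_m$ and $\Sel_m^*$ exchanged.
\item[(b)] If $p^k\Sel_j^*=0$ and $k+c<j$, then $p^{k+c}\Sel_m^*=0$.
\end{itemize}
\end{lemma}

\pf The lattice $Z=Z_{\rho_v}$ is saturated and contains the coboundaries of $L$. So the cocycles with class in $\LL_{v,m}$ are exactly the elements of $Z/p^mZ$. Thus (D3) gives, in the $i$-th summand,
$$\frac{|\Sel_m|}{|\Sel_m^*|}=|\OO/p^m|^{\delta_i}\,\frac{|H^0(\Gamma,M_m)|}{|H^0(\Gamma,M_m^*)|}.$$
It also follows that $\LL_{v,j}$ is the image of $\LL_{v,m}$ under reduction, and its inverse image under $M_j\hookrightarrow M_m$. By duality the same is true of the annihilators.

The groups $H^0$ have order at most $p^c$, and their orders do not decrease with $m$. The long exact sequences therefore show that $\Sel_j\to\Sel_m[p^j]$ has kernel and cokernel of order at most $p^c$; the cokernel embeds in the kernel of $H^1(M_{m-j})\to H^1(M_m)$. The same holds for $\Sel^*$. As $\delta_i\ge0$, we get
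$$|p^j\Sel_m^*|\le p^c\frac{|\Sel_m^*|}{|\Sel_j^*|}\le p^{2c}\frac{|\Sel_m|}{|\Sel_j|}\le p^{3c}|p^j\Sel_m|.$$
The argument is symmetric when $\delta_i=0$. In (b), $p^{k+c}$ kills $\Sel_m^*[p^j]$, so $\Sel_m^*$ has no element of order $p^{k+c+1}$. \epf

\begin{lemma}\label{flat}
Let $C$ be a compact open subset of a smooth condition or of $\NN$, and let $m\ge1$. For all large $j$ the following holds. Given $x\in C$ and $z\in Z_x$, there is $x'\in C$ (with the same $q$, in the case of $\NN$) such that $x'\equiv\exp(p^jz)x\bmod U_{j+m}$ and $Z_{x'}\equiv Z_x\bmod p^m$. The same $j$ work for all $U_0$-conjugates of $C$.
\end{lemma}

\pf Cover $C$ by finitely many compact open charts on which $Z_x\bmod p^m$ is constant. In the case of $\NN$, take $q$ as one coordinate and hold it fixed. On the generators of $\Gamma_v$, Taylor's formula gives $\log((x+\xi)x^{-1})=D_x\xi+O(|\xi|^2)$, where $x+\xi$ is computed in the chart. Since $D_x$ is injective, $|\xi|=O(|D_x\xi|)$. Both estimates are uniform in $x$. Take $x'=x+\xi$ with $D_x\xi=p^jz$. Conjugation by $U_0$ preserves $L$, which gives the last claim. \epf

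Call a system of infinite level {\it unobstructed} if the exponents of the groups $\Sel_m^*$ are bounded as $m\to\infty$.

\begin{lemma}\label{newton}
Let $m>2k+c$, and fix compact subsets of $\NN$ and of the $\X_v$ for $v\in\Sigma_0$. Let $N$ be large in terms of these data. Suppose that a system of level $N$ has its local lifts in $U_0$-conjugates of these sets, and that $p^k\Sel_m^*=0$. Then there is an unobstructed system, with the same $\Sigma$ and the same conditions, whose representation is congruent to $r$ mod $U_{N-2k}$.
\end{lemma}

\pf Enlarge the compact sets to compact open ones. Apply Lemma \ref{linear}, and then Lemma \ref{flat} with $j=N-2k$. The lower bound that this puts on $N$ does not depend on $\Sigma$. We obtain a system of level $N+m-2k>N$ whose local lifts lie in the same compact open sets. It has the same $\LL_{v,m}$, and hence the same $\Sel_m^*$. So the step can be repeated, and the representations and local lifts converge. The limit is unobstructed by Lemma \ref{compare}(b). \epf

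For each $i$ fix a root vector $X\in L_i$ that generates the intersection of $L$ with its root space, and let $\lambda$ be the corresponding linear form.

\begin{lemma}\label{cheb}
Consider a system of level at least $N\ge m$, and let $k\ge0$. Let $\xi\in H^1(\Gamma,M_m)$ and $\psi\in H^1(\Gamma,M_m^*)$ lie in the $i$-th summands, and suppose that neither is killed by $p^{k+3c}$. Let $\gamma\in\Gal(\Omega_N/K_m)$. There are infinitely many primes $w$ with $\phi_w|_{\Omega_N}=\gamma$ such that neither $\lambda(\xi(\phi_w))$ nor $\psi(\phi_w)(X)$ is killed by $p^k$. Either class may be omitted from this statement.
\end{lemma}

\pf By Lemma \ref{bound}, the restriction of $\xi$ to $\Gamma'=\Gal(\overline F/\Omega_N)$ is not killed by $p^{k+2c}$. Its image is an $\HH$-stable subgroup, so by the same lemma it contains $p^{m-k-c-1}L_i/p^mL_i$. Hence the homomorphism $\sigma\mapsto p^k\lambda(\xi(\sigma))$ on $\Gal(\overline F/K_m)$ takes at least $p^{c+1}\ge4$ values on $\Gamma'$. The same argument applies to $\sigma\mapsto p^k\psi(\sigma)(X)$. Each of the two homomorphisms therefore vanishes on at most a quarter of the coset of $\Gamma'$ above $\gamma$. Now apply Chebotarev's theorem. \epf

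\begin{prop}\label{exact}
There is an unobstructed system.
\end{prop}

\pf Put $n=8c$, $m=2n$ and $R=\OO/p^m$. Consider the compact sets of Proposition \ref{deep} together with the sets $C(X,m)$. Take $N$ large enough for Lemma \ref{newton} to apply to them with $(3m,m)$ in place of $(m,k)$. Start with a system of level $N$ from Proposition \ref{deep}.

Suppose that, in some summand $i$, neither $\Sel_m$ nor $\Sel_m^*$ is killed by $p^{n+3c}$. Choose classes $\xi$ and $\psi$ that show this, and apply Lemma \ref{cheb} with $k=n$ and $\gamma=\theta_X^{p^m}$. Add the resulting prime $w$ to the system, with the lift $(g_w,0,q_w)\in C(X,m)$. By (\ref{tangent}) the other summands of the Selmer groups do not change. In the $i$-th summand let $\Sel_m'$ be the new Selmer group, and consider the map
$$\Sel_m'\to RX,\qquad f\mapsto f(\tau_w).$$
Its kernel is $\{f\in\Sel_m:\lambda(f(\phi_w))=0\}$. This has index greater than $|R|^{1/2}$ in $\Sel_m$, by the choice of $\xi$ and $w$. By global reciprocity, $\psi(\phi_w)$ kills the image of the map. So the image is a submodule of $RX$ that does not contain $p^nX$, and it has fewer than $|R|^{1/2}$ elements. Hence $|\Sel_m'|<|\Sel_m|$.

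After finitely many such steps, $p^{n+3c}$ kills $\Sel_m$ or $\Sel^*_m$ in each summand. Lemma \ref{compare}(a) gives $p^{n+6c}\Sel_m^*=0$. Since $n+7c<m$, part (b) gives $p^m\Sel_{3m}^*=0$. Now apply Lemma \ref{newton}. \epf

The representation of an unobstructed system is finitely ramified and full, and it satisfies the conditions at $S$. It ramifies outside $S$, because it does so modulo $U_1$. This proves the first part of Proposition \ref{approx}.

\section{Ramification at the special primes}

Assume now that all $\delta_i$ vanish. By Lemma \ref{compare}(a), the groups $\Sel_m$ of an unobstructed system also have bounded exponent. So no non-zero class in $H^1(\Gamma_\Sigma,\g)$ is tangent to all the local conditions: a multiple of it would give elements of $\Sel_m$ of unbounded order. At the primes of $\Sigma_0\setminus S$, and at the special primes where $r$ is ramified, the tangent space is $Z^1_f$. The second part of Proposition \ref{approx} therefore follows by repeated use of the next result.

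\begin{prop}
If an unobstructed system is unramified at a special prime $v_0$, then there is an unobstructed system with fewer unramified special primes.
\end{prop}

\pf Let $p^a$ kill all $\Sel_m$ and $\Sel_m^*$. Put
$$D=a+3c+1,\qquad k=2a+3D+1+3c,$$
and fix $m>2k+c+5D+1$. Let $R=\OO/p^m$, let $\chi$ generate the $R$-module ${\rm Hom}(R,\Q/\Z)$, and normalise the valuation by $\ord(p)=1$. Let $X_0$ generate the intersection of $L$ with the root space attached to $v_0$. All cohomology classes below lie in the summand $i$ with $X_0\in L_i$. Let $X$ and $\lambda$ be as in Lemma \ref{cheb}, and choose $Y\in L_i$ with $\lambda(Y)=1$.

Fix compact open sets containing the local restrictions of $r$ at $\Sigma$ and the set $C(X,m)$. Take $j\ge m$ so large that Lemma \ref{flat} applies to these sets, and that Lemma \ref{newton} applies to them with $N=j+m$. We also require that $r\bmod U_j$ ramify wherever $r$ does. Say that a prime $w\notin\Sigma$ has {\it error} $\eta\in\OO$ if
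$$\phi_w|_{\Omega_N}=\exp(p^j\eta Y)\,\theta_X^{p^m}.$$
Such a prime splits in $K_m$, and $r(\phi_w)\equiv\exp(p^j\eta Y)g_w\bmod U_N$. Since $p^a\Sel_m^*=0$, (D2) gives a class $f_w\in H^1(\Gamma_{\Sigma\cup\{w\}},M_m)$ that satisfies the conditions $\LL_{v,m}$ on $\Sigma$ and has $f_w(\tau_w)=p^aX$.

We choose primes $w_1$ and $w_2$ with errors $\eta_1=p^{4D+1}$ and $\eta_2=p^{2D}$. Write $f_l=f_{w_l}$, and choose $u_l,b_{sl}\in\OO$ such that, modulo $p^m$,
$$f_l(\tau_{v_0})=u_lX_0,\qquad \lambda(f_l(\phi_{w_s}))=b_{sl}.$$
We claim that the primes can be chosen so that
\begin{equation}\label{small}
\ord(u_1),\ \ord(b_{12}),\ \ord(b_{21})\le D.
\end{equation}
Consider the character of $\LL_{v_0,m}$ that sends a class with $z(\tau_{v_0})=uX_0$ to $p^a\chi(u)$. It kills $\Sel_m$, and it has order $p^{m-a}$ by (\ref{tangent}). Extend it by zero at the other places of $\Sigma$. By (D2) it comes from a global class $\psi_0$, whose order is at least $p^{m-a}$. By Lemma \ref{cheb} choose $w_1$ so that $\psi_0(\phi_{w_1})(X)$ is not killed by $p^{m-D}$. Reciprocity for $f_1$ and $\psi_0$ shows that $p^a\chi(u_1)$ and $p^a\psi_0(\phi_{w_1})(X)$ have the same order. This bounds $\ord(u_1)$.

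In the same way, consider the character $z\mapsto p^a\chi(\lambda(z(\phi_{w_1})))$ of the unramified classes at $w_1$, extended by zero on $\Sigma$. It comes from a class $\psi_1\in H^1(\Gamma_{\Sigma\cup\{w_1\}},M_m^*)$. Both $f_1$ and $\psi_1$ have order at least $p^{m-a}$. Choose $w_2$ so that $p^{m-D}$ kills neither $\lambda(f_1(\phi_{w_2}))$ nor $\psi_1(\phi_{w_2})(X)$. The first condition bounds $\ord(b_{21})$. The second bounds $\ord(b_{12})$, by reciprocity for $f_2$ and $\psi_1$. This proves (\ref{small}).

We have no control over $b_{11}$ and $b_{22}$, so there are two cases. If $\ord(b_{11})\le3D+1$ we discard $w_2$; otherwise we keep both primes. With indices running over the primes that are kept, we solve
\begin{equation}\label{solve}
\sum_lb_{sl}t_l=-\eta_s
\end{equation}
over $E$. Let $\beta$ be the determinant of this system. In the first case $\beta=b_{11}$ and $t_1=-\eta_1/b_{11}$. In the second case $\ord(\beta)=\ord(b_{12}b_{21})\le2D$, and
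$$\beta t_1=b_{12}\eta_2-b_{22}\eta_1,\qquad\beta t_2=b_{21}\eta_1-b_{11}\eta_2$$
have valuations in $[2D,3D]$ and $[4D+1,5D+1]$ respectively. In particular $\ord(t_1u_1)<\ord(t_2u_2)$. In both cases, therefore, $\ord(\beta)\le3D+1$, the $t_l$ lie in $\OO$, and
\begin{equation}\label{ram}
\ord(t_l)\le5D+1,\qquad\ord\Bigl(\sum_lt_lu_l\Bigr)\le5D+1.
\end{equation}

Let $f$ be a cocycle representing $\sum t_lf_l$, and put $r'=\exp(p^jf)r\bmod U_N$. Lemma \ref{flat} provides local lifts of $r'$ at $\Sigma$. By (\ref{solve}) and (\ref{tangent}), it also provides special lifts at the $w_s$, starting from the points $(g_{w_s},0,q_{w_s})$. We obtain a system of level $N$. Its subgroups $\LL_{v,m}$ are the old ones on $\Sigma$, and are given by (\ref{tangent}) at the $w_s$.

Let $\xi$ lie in the $i$-th summand of its Selmer group, with $\xi(\tau_{w_l})=y_lX$. Then $p^a\xi-\sum y_lf_l$ lies in the old Selmer group, so $p^{2a}\xi=p^a\sum y_lf_l$. Evaluating at $\phi_{w_s}$ and applying $\lambda$ gives $p^a\sum_lb_{sl}y_l=0$. Hence $p^a\beta y_l=0$, and $p^{2a+3D+1}\xi=0$. The other summands have not changed. By Lemma \ref{compare}(a), $p^k$ kills the new dual Selmer group.

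Lemma \ref{newton} now gives an unobstructed system whose representation is congruent to $r'$ mod $U_{j+m-2k}$. Since $m-2k>5D+1$, (\ref{ram}) shows that it ramifies at $v_0$ and at the new primes. It is congruent to $r$ mod $U_j$, so it also ramifies wherever $r$ does. \epf

This completes the proof of Proposition \ref{approx}, and with it the proofs of Theorems \ref{main} and \ref{all}.

\section{Questions}

Theorem \ref{main} reduces the description of the closure of the rigid representations to a local problem, which we have not solved. There are local obstructions: for $GL_n$, the Sen weights of a limit of de Rham representations lie in $\Z_p$.

\begin{quest}
For $v\mid p$, which representations $\Gamma_v\to G(E)$ are limits of regular de Rham representations with values in $G(E)$?
\end{quest}

The conjectures of Fontaine--Mazur and Langlands predict that rigid representations are motivic and automorphic. Our construction gives no information about this.

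\begin{quest}
Can the approximations in Theorem \ref{main} be chosen so that their potential automorphy can be proved, for instance when $G=GSp_{2n}$ and the residual representation is arbitrary?
\end{quest}

\section{References}

\begin{description}
\item[{[Be]}] Bellovin, R., {\it $p$-adic Hodge theory in rigid analytic families}, Algebra Number Theory 9 (2015), 371--433.
\item[{[BK]}] Bloch, S., Kato, K., {\it $L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Birkh\"auser (1990), 333--400.
\item[{[CF]}] Colmez, P., Fontaine, J.-M., {\it Construction des repr\'esentations $p$-adiques semi-stables}, Invent. Math. 140 (2000), 1--43.
\item[{[CP]}] Camporino, M., Pacetti, A., {\it Congruences between modular forms modulo prime powers}, arXiv:1312.4925.
\item[{[DT]}] Dotto, A., Thorne, J., {\it On the modularity of residually reducible Galois representations of rank 2}, arXiv:2610.41764.
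\item[{[FKP1]}] Fakhruddin, N., Khare, C., Patrikis, S., {\it Relative deformation theory, relative Selmer groups, and lifting irreducible Galois representations}, Duke Math. J. 170 (2021), 3505--3599.
\item[{[FKP2]}] Fakhruddin, N., Khare, C., Patrikis, S., {\it Lifting and automorphy of reducible mod $p$ Galois representations over global fields}, Invent. Math. 228 (2022), 415--492.
\item[{[K]}] Khare, C., {\it Limits of residually irreducible $p$-adic Galois representations}, Proc. Amer. Math. Soc. 131 (2003), 1999--2006.
\item[{[Ki]}] Kisin, M., {\it Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008), 513--546.
\item[{[KLR]}] Khare, C., Larsen, M., Ramakrishna, R., {\it Constructing semisimple $p$-adic Galois representations with prescribed properties}, Amer. J. Math. 127 (2005), 709--734.
\item[{[KR1]}] Khare, C., Ramakrishna, R., {\it Finiteness of Selmer groups and deformation rings}, Invent. Math. 154 (2003), 179--198.
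\item[{[KR2]}] Khare, C., Ramakrishna, R., {\it Lifting torsion Galois representations}, Forum Math. Sigma 3 (2015), e14.
\item[{[La]}] Lazard, M., {\it Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES 26 (1965).
\item[{[Lu]}] Luo, Y., {\it Lifting mod $p$ Galois representations over global fields}, arXiv:2612.44356.
\item[{[N]}] Nikoloski, S., {\it Forcing ramification in the relative deformation method}, arXiv:2410.03903.
\item[{[NP]}] Nikoloski, S., Patrikis, S., {\it Lifting mod $p^n$ Galois representations}, arXiv:2610.23579.
\item[{[NSW]}] Neukirch, J., Schmidt, A., Wingberg, K., {\it Cohomology of number fields}, 2nd edition, Springer (2008).
\item[{[R]}] Ramakrishna, R., {\it Deforming Galois representations and the conjectures of Serre and Fontaine--Mazur}, Ann. of Math. 156 (2002), 115--154.
\end{description}

\end{document}
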